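# Wall-crossing for the gluing functors on $\mathrm{Bun}_G$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute, in the Grothendieck group, the functors which glue together the Harder–Narasimhan strata of the stack of $G$-bundles on the Fargues–Fontaine curve, for $G=\mathrm{GL}_n$, $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n+1}$ over any $p$-adic field. All pairs of strata and all finite length representations are allowed. For $\mathrm{GL}_n$ the answer is a closed formula in Jacquet modules, Jacquet–Langlands transfers and parabolic inductions, which we obtain by showing that geometric constant terms obey the relations of a loop algebra. For the other two families the answer is a finite recursion.

## 1. Introduction

### 1.1. Prologue

Let $G$ be a reductive group over a $p$-adic field $E$. The category $D(\mathrm{Bun}_G)$ of Fargues–Scholze [FS] is assembled from the derived categories of smooth representations of the groups $G_b(E)$, for $b\in B(G)$. The way these pieces are attached to each other is recorded by the gluing functors $i_{b'}^*i_{b*}$. A basic problem is to describe these functors in terms of representation theory.

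They preserve finite length [HHS]. They vanish for $b'\neq b$ at irreducible parameters of $\mathrm{GL}_n$ [ALB] and on sufficiently generic principal series [Ham]. Hamann–Imai [HI] found the costalks of the constant sheaf, and Miles [Mil] computed nonzero examples for $\mathrm{GL}_2$. We are not aware of a general formula, even for Euler characteristics and $G=\mathrm{GL}_3$. In this paper we solve the problem at the level of Euler characteristics for three families of groups.

### 1.2. Main results

Our coefficients are $\Lambda=\overline{\mathbb Q}_\ell$. Call a sheaf $A$ *finite* if each stalk $i_b^*A$ is bounded with finite length cohomology. Its stalks then define a class
$$[A]\in K(G):=\prod_{b\in B(G)}\mathrm{Groth}(G_b(E)).$$

We begin with $\mathrm{GL}_n$. For $\alpha=(n,d)\in\mathbb Z_{>0}\times\mathbb Z$, let $\mathcal E_\alpha$ be the semistable bundle of rank $n$ and degree $d$. Write $\mu(\alpha)=d/n$ for its slope and $j_\alpha$ for the inclusion of its stratum. Let
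$$\mathrm{LJ}_\alpha:\mathrm{Groth}(\mathrm{GL}_n(E))\to\mathrm{Groth}(\mathrm{Aut}\,\mathcal E_\alpha)$$
be Badulescu's Jacquet–Langlands map [Bad], which is surjective. The space $K=\bigoplus_nK(\mathrm{GL}_n)$ is a commutative ring: one takes direct sums of bundles, parabolically inducing factors of equal slope and tensoring factors of distinct slopes.

For a sequence $\alpha_\bullet=(\alpha_1,\dots,\alpha_k)$ with $\alpha_i=(n_i,d_i)$ and sum $\alpha$, and for $\pi\in\mathrm{Groth}(\mathrm{GL}_n(E))$, put
$$\pi_{\alpha_\bullet}=(\mathrm{LJ}_{\alpha_1}\times\dots\times\mathrm{LJ}_{\alpha_k})(r_{n_1,\dots,n_k}\pi)\in K.$$
Here $r$ is the normalized Jacquet functor, and the class lives on the bundle $\bigoplus\mathcal E_{\alpha_i}$. Define two subsets of $\{1,\dots,k-1\}$:
$$N(\alpha_\bullet)=\{i:\mu(\alpha_i)\le\mu(\alpha_{i+1})\},\qquad S(\alpha_\bullet)=\{i:\mu(\alpha_1+\dots+\alpha_i)<\mu(\alpha)\}.$$

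**Theorem 1.2.1.**

1. *For all $\alpha=(n,d)$ and all $\pi\in\mathrm{Groth}(\mathrm{GL}_n(E))$,*
$$[j_{\alpha*}\mathrm{LJ}_\alpha\pi]=\sum_{\substack{\alpha_1+\dots+\alpha_k=\alpha\\ N(\alpha_\bullet)=S(\alpha_\bullet)}}(-1)^{|S(\alpha_\bullet)|}\,\pi_{\alpha_\bullet}.$$
*Each stalk receives finitely many terms.*
2. *If $b$ corresponds to $\mathcal E_{\beta_1}\oplus\dots\oplus\mathcal E_{\beta_m}$ with distinct slopes, then $[i_{b*}(\tau_1\boxtimes\dots\boxtimes\tau_m)]=\prod_i[j_{\beta_i*}\tau_i]$.*
3. *The costalks $i_{b'}^!i_{b!}$ are given by the same formulas, with the inequalities defining $N$ and $S$ reversed.*

For example, if $\pi$ is a representation of $\mathrm{GL}_2(E)$ placed on the trivial bundle, then every non-semistable stalk of $j_*\pi$ in degree zero has class $r_B\pi-r_{B^-}\pi$.

This formula comes from a structure theorem. The ring $K$ is a completed polynomial ring in variables $x_{\Delta,d}$. Here $\Delta$ is a Zelevinsky segment of rank $n(\Delta)$, and $x_{\Delta,d}$ is the corresponding discrete series representation of $\mathrm{Aut}\,\mathcal E_{(n(\Delta),d)}$. Write $\Delta=\Delta_1|\cdots|\Delta_k$ if $\Delta$ is cut into consecutive segments, listed from the top down. Set
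$$a_{\Delta,d}=\sum x_{\Delta_1,d_1}\cdots x_{\Delta_k,d_k},$$
summing over all cuts into nonempty segments and all $d_1+\dots+d_k=d$ for which the slopes $d_i/n(\Delta_i)$ strictly decrease. Put $a_\Delta(t)=\sum_da_{\Delta,d}t^d$ and $a_\emptyset(t)=1$.

**Theorem 1.2.2.** *The coproduct $c$ on $K$ defined by the geometric constant term functors is a ring homomorphism, and*
$$c(a_\Delta(t))=\sum_{\Delta=\Delta'|\Delta''}a_{\Delta'}(t)\otimes a_{\Delta''}(t),$$
*where $\Delta'$ or $\Delta''$ may be empty.*

This is the rule for multiplying unitriangular matrices whose entries are series in $t$. Zelevinsky's Hopf algebra [Zel] is the ring of functions on a unipotent group (see [LNT]), so passing from representations to sheaves replaces that group by its loop group. One may compare the appearance of loop algebras in Hall algebras of curves [Kap]. Up to normalization, the stalks of $a_{\Delta,d}$ are given by Shin's maps $\mathrm{Red}_b$ [Shi].

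Now let $G_n$ be $\mathrm{Sp}_{2n}$ or split $\mathrm{SO}_{2n+1}$. Restricting characters on the basic strata to elliptic elements gives a quotient $\mathrm{ell}:K(G_n)\to\mathrm{Ell}(G_n)$. On it the standard Hecke operator acts by an explicit finite sum $T$ over stable conjugates, recalled in Theorem 2.3.4. If $n(\Delta)=k$, let $e_{\Delta,d}:K(G_n)\to K(G_{n-k})$ extract the coefficient of $x_{\Delta,d}$ from the constant term for $\mathrm{GL}_k\times G_{n-k}$. Put
$$J_{\Delta,d}=\mathrm{ell}\circ(e_{\Delta,d}-e_{\Delta^\vee,-d}).$$
For $d=0$ this involves only ordinary Jacquet modules. For $d>0$ it compares a stalk with a costalk.

**Theorem 1.2.3.** *The maps $J_{\Delta,d}$ factor through $\mathrm{Ell}(G_n)$, and*
$$J_{\Delta,d}=\begin{cases}J_{\Delta,0}&d\text{ even},\\[2pt] \frac1{2k}\,(J_{\Delta,0}\circ T-T\circ J_{\Delta,0})&d\text{ odd}.\end{cases}$$
*These identities determine all the classes $[i_{b'}^*i_{b*}\tau]$ for $G_n$, by a finite recursion whose inputs are Jacquet modules and elliptic characters.*

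Here is the idea of the proofs. By the second adjointness theorem of Hamann–Hansen–Scholze [HHS] and Takaya [Tak], stalks and costalks are constant terms for opposite parabolics. As in those papers, we pass from one parabolic to another through adjacent ones. The task is to compute the jump across a single wall.

When the two slopes adjacent to the wall are equal, the jump is a difference of Jacquet modules. We reach this case by Hecke modifications. A Hecke operator modifies all blocks of a Levi subgroup at once, but the Weil group acts differently on the contributions of different blocks, so the blocks can be moved one at a time. Blocks with the same parameter are handled by deforming them apart.

### 1.3. Some applications

The first application is an analogue of Laumon's theorem [Lau] that $j_!$ and $j_*$ have the same Euler characteristics on varieties.

**Corollary 1.3.1.** *Let $A$ be a finite sheaf on $\mathrm{Bun}_{\mathrm{GL}_n}$. Then $i_b^*A$ and $i_b^!A$ have the same virtual restriction to every compact open subgroup of $G_b(E)$.*

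On the whole group the equality usually fails, and we can say exactly when it holds.

**Corollary 1.3.2.** *Let $\tau$ be an irreducible representation of $\mathrm{Aut}\,\mathcal E_\alpha$. Then $[j_{\alpha!}\tau]=[j_{\alpha*}\tau]$ if and only if $\tau$ is the full parabolic induction of a representation $\rho_1\boxtimes\dots\boxtimes\rho_m$ in which each $\rho_i$ has irreducible semisimple $L$-parameter.*

We also determine the standard Hecke operator between any two strata, with its Weil group action (Corollary 5.3.1).

### 1.4. Scope

We compute Euler characteristics, not individual cohomology sheaves, and we do not treat other reductive groups. The proofs use neither the categorical local Langlands conjecture (see [HM]) nor the local Langlands correspondence for classical groups.

### Notation

Fix a finite extension $E/\mathbb Q_p$ with Weil group $W_E$ and residue field $\mathbb F_q$, a prime $\ell\ne p$, and an isomorphism $\Lambda\cong\mathbb C$. This fixes $\sqrt q$. Grothendieck groups are tensored with $\Lambda$. Induction and Jacquet functors are normalized.

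We use the sheaf theory of [HHS], based on [Sch]. It satisfies excision, and on $\mathrm{Bun}_G$ it is $D_{\mathrm{lis}}$. The functors $i_b^*,i_b^!,i_{b!},i_{b*}$ are always the renormalized ones of [HHS, Definition 2.2.3]. They differ from the naive ones by a shift and an unramified twist, both trivial for basic $b$.

## 2. Grothendieck groups of sheaves on $\mathrm{Bun}_G$

In this section $G$ is any split connected reductive group.

### 2.1. Stalks, costalks and constant terms

For a parabolic $P=MU$, consider the maps $\mathrm{Bun}_M\xleftarrow{\mathfrak q}\mathrm{Bun}_P\xrightarrow{\mathfrak p}\mathrm{Bun}_G$, and put
$$\mathrm{CT}_P(A)=\mathfrak q_!\mathfrak p^*A\otimes\mathcal L,\qquad\mathcal L=\delta_P^{1/2}[\dim\mathrm{Bun}_P].$$
By base change, these functors are transitive in $P$ and compatible with exterior products. We need the following results from [HHS, Theorems 1.2.1 and 1.3.1, Corollaries 2.2.1 and 2.2.5], combined in (2) with pure inner twisting.

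**Theorem 2.1.1.** *Let $b\in B(M)$ be basic, and write $b$ also for its image in $B(G)$.*

1. *$\mathrm{CT}_P$ preserves ULA objects, for any coefficient ring, and sends compact objects to objects which are compact on each component. The functors $i_{b'*}$, for $b'\in B(G)$, send finite length representations to finite sheaves.*
2. *If $b$ is basic in $G$, the stalk of $\mathrm{CT}_P(A)$ at $b$ is the Jacquet module $r_{P_b}(i_b^*A)$.*
3. *If the vector bundle attached to $b$ and $\mathrm{Lie}\,U$ has only positive slopes, this stalk is $i_b^*A$. If it has only negative slopes, this stalk is $i_b^!A$.*
4. *Verdier duality satisfies $\mathbb D\circ\mathrm{CT}_P\cong\mathrm{CT}_{P^-}\circ\mathbb D$.*

A sheaf is both compact and ULA exactly when it is finite and has finitely many nonzero stalks [FS, Theorem I.5.1]. A given stalk of $\mathrm{CT}_P(A)$ depends only on the restriction of $A$ to a quasicompact open substack [Tak, §2], and there $A$ is a finite extension of the sheaves $i_{b!}i_b^*A$. Hence $\mathrm{CT}_P$ preserves finite sheaves and induces a map $K(G)\to K(M)$. This map is *continuous*, meaning that each component of the output depends on only finitely many components of the input.

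By (3), there is also a continuous map
$$\Psi:K(G)\to K(G),\qquad\Psi[A]=([i_b^!A])_b.$$
It is unitriangular for the closure order, in which each point has finitely many generizations. So it is invertible. The only nonzero costalk of $i_{b*}\tau$ is $\tau$, and the stalks of $\mathbb DA$ are dual to the costalks of $A$. Therefore
$$[i_{b*}\tau]=\Psi^{-1}(\tau),\qquad[\mathbb DA]=(\Psi[A])^\vee.\tag{2.1}$$
Our problem is to compute $\Psi$.

### 2.2. Hecke operators

For $V\in\mathrm{Rep}(\hat G)$, the Hecke operator $T_V(A)=h_{2!}(h_1^*A\otimes\mathcal S_V)$ preserves compact objects and ULA objects, and carries an action of $W_E$ [FS, §IX.2]. For $w\in W_E$ we obtain a continuous endomorphism $T_{V,w}$ of $K(G)$, by replacing each composition factor $\sigma\boxtimes\tau$ of a stalk of $T_VA$, viewed as a representation of $W_E\times G_b(E)$, with $\mathrm{tr}\,\sigma(w)\cdot\tau$.

The following compatibility goes back to Braverman–Gaitsgory [BG]. On the Fargues–Fontaine curve, the analogue for Eisenstein series from a Borel is [Ham, Theorem 6.1], and a general version is announced in [HHS]. We include the proof that we need.

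**Proposition 2.2.1.** *We have $\mathrm{CT}_P\circ T_{V,w}=T_{V|\hat M,w}\circ\mathrm{CT}_P$ as maps $K(G)\to K(M)$.*

*Proof.* By base change, $\mathfrak q_!\mathfrak p^*T_VA$ is the $!$-pushforward of $h_1^*A\otimes\mathcal S_V$ from the stack of modifications $\mathcal E_1\dashrightarrow\mathcal E_2$ equipped with a $P$-reduction of $\mathcal E_2$. At a geometric point, such a reduction induces one of $\mathcal E_1$. The stack is thus stratified by the stacks $\mathrm{Hck}_P^\lambda$ of modifications of $P$-bundles of type $\lambda\in\pi_1(M)$, and finitely many strata meet the support of $\mathcal S_V$ [FS, Proposition VI.3.1].

Factor the projection from a stratum as
$$\mathrm{Hck}_P^\lambda\xrightarrow{\ u\ }\mathrm{Bun}_P\times_{\mathrm{Bun}_M,h_1}\mathrm{Hck}_M^\lambda\to\mathrm{Hck}_M^\lambda\xrightarrow{h_2}\mathrm{Bun}_M\times\mathrm{Div}^1.$$
The sheaf $h_1^*A$ is a pullback along $u$, and $u$ is locally the map $\mathrm{Gr}_P\to\mathrm{Gr}_M$. By the compatibility of geometric Satake with constant terms [FS, Proposition VI.7.13 and §IX.7.1], $u_!\mathcal S_V$ is the pullback of $\mathcal S_{V_\lambda}[-m](-m/2)$. Here $V_\lambda$ is the $\lambda$-isotypic part of $V$ for $Z(\hat M)$, and $m=\pm\langle2\rho_G-2\rho_M,\lambda\rangle$. This sign and those below depend only on conventions, and not on $G$, $P$ or $\lambda$.

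The stratum therefore contributes to $\mathrm{CT}_PT_VA$ the object
$$h_{2!}\big(h_1^*\mathrm{CT}_P(A)\otimes\mathcal S_{V_\lambda}\otimes\kappa\big),\qquad\kappa=h_1^*\mathcal L^{-1}\otimes h_2^*\mathcal L\,[-m](-m/2).$$
The sheaf $\mathcal L$ is pulled back, along the character $\det\mathrm{Lie}\,U$, from the sheaf $|\cdot|^{1/2}[\pm\deg]$ on $\mathrm{Bun}_{\mathbb G_m}$. The modification changes the associated line bundle by $\mathcal O(\pm mD)$, where $D\in\mathrm{Div}^1$. Class field theory [FS, §IX.6] gives
$$h_1^*\mathcal L^{-1}\otimes h_2^*\mathcal L\cong\Lambda[\pm m](\eta m/2)$$
for a universal sign $\eta$. So $\kappa$ is an even shift of $\Lambda((\eta-1)m/2)$, and it remains to show that $\eta=1$.

Take $G=\mathrm{GL}_2$, $P=B$, $V$ standard and $A=\Lambda$. Then $\mathrm{CT}_B(\Lambda)=\mathcal L^{-1}$ by [HI], and $T_V\Lambda=\Lambda\otimes R\Gamma(\mathbb P^1)[1](1/2)$. So the Tate twists occurring in $\mathrm{CT}_BT_V\Lambda$ are $\pm1/2$. The two strata have $m=\pm1$ and contribute the twists $(2\eta-1)m/2$. Hence $\eta=1$. ∎

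### 2.3. Elliptic classes

For a reductive group $H$ and $y\in\mathrm{Groth}(H(E))$, let $\mathrm{ell}(y)$ be the restriction of its character to the elliptic regular set. It vanishes exactly when $y$ is a combination of properly induced representations [Kaz]. We recall a standard consequence.

**Lemma 2.3.1.** *The class $y$ can be reconstructed from the functions $\mathrm{ell}(r_Ly)$, where $L$ runs over the standard Levi subgroups of $H$, including $H$.*

*Proof.* Let $F^j$ be the span of the representations induced from Levis of corank at least $j$. If $y\in F^j$, write $y\equiv\sum_Li_L(\sigma_L)$ modulo $F^{j+1}$, with one $L$ from each conjugacy class of corank $j$. By averaging, we may assume that $\sigma_L$ is invariant under $W_L=N_H(L)/L$. The geometric lemma gives $\mathrm{ell}(r_Ly)=|W_L|\,\mathrm{ell}(\sigma_L)$. Thus $y\equiv\sum_L|W_L|^{-1}i_L(y_L)$ modulo $F^{j+1}$, for any classes $y_L$ with $\mathrm{ell}(y_L)=\mathrm{ell}(r_Ly)$. Subtract this sum and repeat. ∎

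Let $\mathrm{ell}:K(G)\to\mathrm{Ell}(G)$ record the elliptic characters of the basic components. A *standard family* is a family of classes
$$x_\chi=[i_{b!}\,i_L^{G_b}(\sigma\chi)]\in K(G),$$
where $L\subset G_b$ is a Levi subgroup, $\sigma$ is irreducible, and $\chi$ runs over the torus of unramified characters of $L(E)$. We require that $b$ be non-basic or that $L\ne G_b$. A continuous map out of $K(G)$ factors through $\mathrm{Ell}(G)$ if and only if it kills all standard families.

**Lemma 2.3.2.** *Fix $b'\in B(G)$ and a standard family $x_\chi$. Let $F(x)$ denote either $(T_{V,w}x)_{b'}$ or $(x-\Psi x)_{b'}$.*

1. *If $\mathrm{ell}\,F(x_\chi)=0$ for a Zariski dense set of $\chi$, then this holds for all $\chi$.*
2. *Let $\Sigma$ be a set of irreducible representations of $G_{b'}(E)$ which is countable up to twisting by unramified characters coming from $G$. For a Zariski dense set of $\chi$, no member of $\Sigma$ occurs in $F(x_\chi)$.*

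*Proof.* For (1) we argue as in [HKW, Theorem 6.5.4] and [HHS, §7.3]. Let $\mathcal R$ be the coordinate ring of the torus of characters $\chi$. The universal induced representation defines a ULA sheaf with coefficients in $\mathcal R$. The functors $i_{b'}^*$, $i_{b'}^*T_V$ and $i_{b'}^!$ preserve ULA objects. They commute with specialization at $\chi$, since they are $\mathcal R$-linear and the residue field at $\chi$ is a perfect $\mathcal R$-complex. Taking invariants under an open pro-$p$ subgroup gives perfect complexes over $\mathcal R$. So $\chi\mapsto\mathrm{tr}(f\mid F(x_\chi))$ is a regular function for every test function $f$. Now take $f$ supported on the elliptic regular set.

For (2), let $A$ be the sheaf defining $x_\chi$. Its constituents have a common Fargues–Scholze parameter $\hat\chi\varphi$, where $\varphi$ is fixed and $\hat\chi$ is the unramified $Z(\hat L)$-valued parameter of $\chi$ [FS, Theorems I.9.6 and IX.7.2]. We claim that $i_{b'!}\tau$ has this same parameter whenever $\tau$ occurs in $F(x_\chi)$.

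For $T_V$ the claim holds because excursion operators commute with Hecke operators. Suppose $\tau$ occurs in $i_{b'}^!A$. Then some irreducible $\tau'$ with the same cuspidal support satisfies
$$R\mathrm{Hom}(i_{b'!}\tau',A)=R\mathrm{Hom}(\tau',i_{b'}^!A)\ne0,$$
and this forces the parameters to agree.

Since $\hat L$ is a proper Levi of $\hat G$, the semisimple class of $\hat\chi\varphi(\mathrm{Frob})$ in the adjoint group is a nonconstant function of $\chi$. The $\chi$ for which a member of $\Sigma$ occurs therefore lie in countably many proper subvarieties. As $\Lambda$ is uncountable, the complement is dense. ∎

**Corollary 2.3.3.** *The operator $T_{V,w}$ descends to $\mathrm{Ell}(G)$.*

*Proof.* For basic $b'$, the irreducible representations of $G_{b'}(E)$ with nonzero elliptic character are countable up to unramified twist [BDK, §3]. Apply both parts of Lemma 2.3.2. ∎

For $w=1$ the descended operator is known, by [HKW, Proposition 6.4.5 and Theorem 6.5.2]. We state the result up to a convention, exchanging $V$ with its dual, which will play no role.

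**Theorem 2.3.4** (Hansen–Kaletha–Weinstein). *Let $V$ be irreducible of highest weight $\xi$. Let $b$ be basic, and let $\gamma\in G_b(E)$ be elliptic and strongly regular with centralizer $Z_\gamma$. Then for $\Theta\in\mathrm{Ell}(G)$,*
$$(T_{V,1}\Theta)_b(\gamma)=(-1)^{\langle2\rho_G,\xi\rangle}\sum_{\lambda\in X_*(Z_\gamma)}\dim V[\lambda]\cdot\Theta_{b_\lambda}(\gamma_\lambda).$$
*Here $\gamma_\lambda\in G_{b_\lambda}(E)$ is the stable conjugate of $\gamma$ whose relative position is the class of $\lambda$ in $B(Z_\gamma)$.*

## 3. General linear groups

### 3.1. Two coproducts

A segment is a set $\Delta=\{\rho,\rho|\cdot|,\dots,\rho|\cdot|^{l-1}\}$, with $\rho$ a supercuspidal representation of some $\mathrm{GL}_h(E)$. Its rank is $n(\Delta)=lh$. Let $\mathrm{St}_\Delta$ be the associated essentially square-integrable representation. Zelevinsky's Hopf algebra $R=\bigoplus_n\mathrm{Groth}(\mathrm{GL}_n(E))$ is the polynomial ring on the $\mathrm{St}_\Delta$. With upper triangular parabolics, its coproduct is
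$$r(\mathrm{St}_\Delta)=\sum_{\Delta=\Delta'|\Delta''}\mathrm{St}_{\Delta'}\otimes\mathrm{St}_{\Delta''}.$$

For $\mu\in\mathbb Q$, let $R_\mu$ be the analogous Hopf algebra for the groups $\mathrm{Aut}\,\mathcal E_\alpha$ with $\mu(\alpha)=\mu$. We use the following facts [DKV, Tad, Bad].

- $R_\mu$ is the polynomial ring on the Jacquet–Langlands transfers $x_{\Delta,d}$ of the $\mathrm{St}_\Delta$, for those $\Delta$ with $d=\mu\,n(\Delta)\in\mathbb Z$.
- The elliptic characters of the $x_{\Delta,d}$ are linearly independent. That of $x_{\Delta,d}$ is $(-1)^{(n(\Delta)-1)d}$ times that of $\mathrm{St}_\Delta$.
- The maps $\mathrm{LJ}_\alpha$ of slope $\mu$ form a map of Hopf algebras $\mathrm{LJ}_\mu:R\to R_\mu$. It sends $\mathrm{St}_\Delta$ to $x_{\Delta,\mu n(\Delta)}$ if $\mu\,n(\Delta)\in\mathbb Z$, and to zero otherwise.

The monomial $\prod x_{\Delta_i,d_i}$ lives on the bundle $\bigoplus\mathcal E_{(n(\Delta_i),d_i)}$. An element of $K$ is a formal sum of monomials of bounded rank, with finitely many on each bundle. Tensor powers of $K$ are completed in the same way. The functors $\mathrm{CT}_P$ define a continuous coassociative coproduct $c$ on $K$. We do not yet know that it is multiplicative.

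Order bundles by their Harder–Narasimhan polygons, so that semistable bundles are minimal. This order is compatible with direct sums, and $a_{\Delta,d}-x_{\Delta,d}$ lives on non-semistable bundles. Hence the substitution $\theta:x_{\Delta,d}\mapsto a_{\Delta,d}$ is a continuous unitriangular ring automorphism of $K$. The substitution
$$c_0:x_{\Delta,d}\mapsto\sum_{\Delta=\Delta'|\Delta'',\ d'+d''=d}x_{\Delta',d'}\otimes x_{\Delta'',d''},\qquad x_{\emptyset,d}:=\delta_{d,0},$$
is continuous for the same reason. So $c'=(\theta\otimes\theta)\,c_0\,\theta^{-1}$ is a continuous, multiplicative, coassociative coproduct. Theorem 1.2.2 asserts that $c=c'$.

Let $e_{\Delta,d}:K\to\Lambda$ be the coefficient of $x_{\Delta,d}$. Write $*$ and $*'$ for the products on continuous functionals dual to $c$ and $c'$. For a sequence $s=((\Delta_1,d_1),\dots,(\Delta_k,d_k))$, put
$$e_s=e_{\Delta_1,d_1}*\dots*e_{\Delta_k,d_k},$$
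and define $e'_s$ likewise using $*'$. Call $s$ *dominant* if its slopes $d_i/n(\Delta_i)$ weakly decrease.

Finally, put $\epsilon(\Delta_1,\Delta_2)=1$ if $\Delta_1|\Delta_2$ is a segment, $\epsilon(\Delta_1,\Delta_2)=-1$ if $\Delta_2|\Delta_1$ is a segment, and $\epsilon(\Delta_1,\Delta_2)=0$ otherwise. A term with coefficient $\epsilon=0$ is omitted.

**Lemma 3.1.1.**

1. *The commutator of $e_{\Delta_1,d_1}$ and $e_{\Delta_2,d_2}$ for $*'$ is $\epsilon(\Delta_1,\Delta_2)\,e_{\Delta_1\cup\Delta_2,d_1+d_2}$.*
2. *If $s$ is dominant, then $e_s=e'_s$.*
3. *The $e_s$ with $s$ dominant separate the elements of $K$.*

*Proof.* (1) Each $e_{\Delta,d}$ is a derivation at the augmentation of $K$. Since $c'$ is multiplicative, so is the commutator. It therefore suffices to evaluate on the generators $a_{\Delta,d}$, where the formula is immediate.

(2) Fix $\mu_1\ge\dots\ge\mu_k$. Compose each iterated coproduct with the projection to $R_{\mu_1}\otimes\dots\otimes R_{\mu_k}$. For $c'$ we get the continuous ring homomorphism
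$$a_{\Delta,d}\mapsto\sum x_{\Delta_1,d_1}\otimes\dots\otimes x_{\Delta_k,d_k},$$
where the sum is over cuts into possibly empty segments such that the $d_i=\mu_in(\Delta_i)$ are integers with sum $d$.

For $c$, use transitivity and Theorem 2.1.1(2) and (3). The map first projects $K$ to the tensor product of the $R_\mu$ over the distinct $\mu$ among the $\mu_i$, and then applies iterated Jacquet coproducts. This is also a continuous ring homomorphism, and it has the same values on the $a_{\Delta,d}$.

(3) By the description just given, these functionals record the elliptic parts of all Jacquet modules of all stalks. Apply Lemma 2.3.1. ∎

### 3.2. The loop relations

Of the two Hecke operators attached to the standard representation and its dual, let $T_w$ come from the one which raises degrees by one. Proposition 2.2.1 gives
$$(f*g)\circ T_w=(f\circ T_w)*g+f*(g\circ T_w)\tag{3.1}$$
for all continuous functionals $f$ and $g$.

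For supercuspidal $\rho$, Anschütz–Le Bras [ALB, Theorem 1.2] show that the direct sum over $d$ of the extensions by zero of the $x_{\{\rho\},d}$ is a Hecke eigensheaf, whose eigenvalue is the $L$-parameter of $\rho$. Thus
$$T_w\,x_{\{\rho\},d}=\varphi_\rho(w)\,x_{\{\rho\},d+1},\tag{3.2}$$
where $\varphi_\rho$ is the character of that parameter, or of its dual, according to convention. In either case the $\varphi_\rho$ are distinct irreducible characters of $W_E$. Put $\varphi_\Delta=\sum_{\rho\in\Delta}\varphi_\rho$, so that $\varphi_\Delta(1)=n(\Delta)$. If $\Delta_1\ne\Delta_2$, then $\varphi_{\Delta_1}$ and $\varphi_{\Delta_2}$ are linearly independent.

**Proposition 3.2.1.** *For all segments and all degrees:*

1. $e_{\Delta,d}\circ T_w=\varphi_\Delta(w)\,e_{\Delta,d-1}$;
2. $e_{\Delta_1,d_1}*e_{\Delta_2,d_2}-e_{\Delta_2,d_2}*e_{\Delta_1,d_1}=\epsilon(\Delta_1,\Delta_2)\,e_{\Delta_1\cup\Delta_2,d_1+d_2}$.

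*Proof.* Write $B(d_1,d_2)$ for the left side of (2), and put $n_i=n(\Delta_i)$. We begin with two observations.

First, (2) holds at $(d_1,d_2)=(Nn_1,Nn_2)$ for every $N\in\mathbb Z$. Indeed, both orderings are then dominant, so Lemma 3.1.1 applies.

Second, if (1) holds for $\Delta_1$ and $\Delta_2$, then (3.1) gives
$$B(d_1,d_2)\circ T_w=\varphi_{\Delta_1}(w)\,B(d_1-1,d_2)+\varphi_{\Delta_2}(w)\,B(d_1,d_2-1).\tag{3.3}$$

*Proof of (1).* By Corollary 2.3.3, $e_{\Delta,d}\circ T_w$ kills all monomials with at least two factors. It also kills $x_{\Delta',d-1}$ for $\Delta'\ne\Delta$. This is because Hecke operators preserve Fargues–Scholze parameters, and for inner forms of $\mathrm{GL}_n$ these are the usual semisimple parameters [HKW, Theorem 1.0.3]. Hence
$$e_{\Delta,d}\circ T_w=U_d(w)\,e_{\Delta,d-1}$$
for a virtual character $U_d$ of $W_E$ with integer multiplicities. In Theorem 2.3.4 there are $n(\Delta)$ terms, and the sign $(-1)^{n(\Delta)-1}$ cancels the Jacquet–Langlands sign. So $U_d(1)=n(\Delta)$.

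We show that $U_d=\varphi_\Delta$ by induction on the length of $\Delta$. Length one is (3.2). Otherwise write $\Delta=\Delta_1|\Delta_2$ with both parts nonempty, so that (3.3) is available. Let $u_i(d)\in\mathbb Z$ be the multiplicity in $U_d$ of a fixed irreducible constituent of $\varphi_{\Delta_i}$.

Suppose that $B(d_1,d_2)=g\,e_{\Delta,d}$, with $d=d_1+d_2$ and $g\in\mathbb Z$. The characters $\varphi_{\Delta_1}$ and $\varphi_{\Delta_2}$ have no common constituent, so (3.3) implies
$$B(d_1-1,d_2)=g\,u_1(d)\,e_{\Delta,d-1},\qquad B(d_1,d_2-1)=g\,u_2(d)\,e_{\Delta,d-1}.$$
Descending from $(Nn_1,Nn_2)$ with $N\gg0$, we find that $B(d_1,d_2)=g(d_1,d_2)\,e_{\Delta,d_1+d_2}$ for all $(d_1,d_2)$. Moreover, the integer $g(d_1,d_2)$ divides $g(d_1',d_2')$ whenever $d_1'\le d_1$ and $d_2'\le d_2$.

But $g(Nn_1,Nn_2)=1$ also for $N\ll0$. So all the $g(d_1,d_2)$ and $u_i(d)$ are $\pm1$. Now (3.3) reads $U_d=u_1(d)\varphi_{\Delta_1}+u_2(d)\varphi_{\Delta_2}$. Since $U_d(1)=n_1+n_2$, both signs are $+$.

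*Proof of (2) when $\Delta_1\ne\Delta_2$.* By (1), the difference of the two sides of (2) satisfies the recursion (3.3). Since $\varphi_{\Delta_1}$ and $\varphi_{\Delta_2}$ are linearly independent, its vanishing at $(d_1,d_2)$ implies its vanishing at $(d_1-1,d_2)$ and at $(d_1,d_2-1)$. It vanishes at every $(Nn_1,Nn_2)$, hence everywhere.

*Proof of (2) when $\Delta_1=\Delta_2=\Delta$.* We must show that $B=0$. We first show that $B(d_1,d_2)$ factors through $\mathrm{ell}$. By antisymmetry we may assume $d_1>d_2$. Put $k=n(\Delta)$, and let $b'$ be the bundle $\mathcal E_{(k,d_1)}\oplus\mathcal E_{(k,d_2)}$.

For segments $\Gamma_1,\Gamma_2$ of rank $k$, Theorem 2.1.1(3) identifies the commutator of $e_{\Gamma_1,d_1}$ and $e_{\Gamma_2,d_2}$, evaluated at $x$, with the coefficient of $x_{\Gamma_1,d_1}x_{\Gamma_2,d_2}$ in $(x-\Psi x)_{b'}$. These coefficients are the coordinates of $\mathrm{ell}\,(x-\Psi x)_{b'}$.

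Let $x=x_\chi$ run through a standard family. The coordinates with $\Gamma_1\ne\Gamma_2$ vanish by the previous case. The irreducible representations contributing to a coordinate with $\Gamma_1=\Gamma_2$ are countable up to simultaneous unramified twist. By Lemma 2.3.2(2), these coordinates vanish for a dense set of $\chi$. By Lemma 2.3.2(1), they vanish for all $\chi$. So $B(d_1,d_2)$ factors through $\mathrm{ell}$.

Now evaluate (3.3) on $x_{\Gamma,d_1+d_2-1}$, where $n(\Gamma)=2k$. By (1), the left side is $\varphi_\Gamma(w)\,B(d_1,d_2)(x_{\Gamma,d_1+d_2})$. The right side is a multiple of $\varphi_\Delta(w)$. By linear independence, $B(d_1,d_2)(x_{\Gamma,d_1+d_2})=0$. Hence $B=0$. ∎

*Proof of Theorem 1.2.2.* We show that $e_s=e'_s$ by induction on the length of $s$. By Proposition 3.2.1(2) and Lemma 3.1.1(1), exchanging two adjacent entries changes $e_s$ and $e'_s$ by corresponding shorter terms. By induction, it therefore leaves $e_s-e'_s$ unchanged. After finitely many exchanges $s$ is dominant, and Lemma 3.1.1(2) applies.

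It follows that
$$(e_s\otimes e_{s'})\circ c=e_{ss'}=e'_{ss'}=(e_s\otimes e_{s'})\circ c'$$
for all $s$ and $s'$, where $ss'$ is the concatenation. By Lemma 3.1.1(3), $c=c'$. ∎

### 3.3. The wall-crossing formula

Define $a^-_{\Delta,d}$ in the same way as $a_{\Delta,d}$, but with strictly increasing slopes.

**Corollary 3.3.1.** *The map $\Psi$ is the continuous ring automorphism of $K$ with $\Psi(a_{\Delta,d})=a^-_{\Delta,d}$.*

*Proof.* Fix $\mu_1<\dots<\mu_k$. By Theorem 2.1.1(3), the part of $\Psi x$ on bundles with slopes among the $\mu_i$ is the projection of the iterated coproduct of $x$ to $R_{\mu_1}\otimes\dots\otimes R_{\mu_k}$. By Theorem 1.2.2, this is multiplicative in $x$, and it sends $a_{\Delta,d}$ to the corresponding part of $a^-_{\Delta,d}$. ∎

What remains is to invert a Harder–Narasimhan recursion. This combinatorics is due to Zagier [Zag], Reineke [Rei] and Joyce [Joy]. We give the short argument.

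*Proof of Theorem 1.2.1.* Part (2) follows from (2.1) and the multiplicativity of $\Psi^{-1}$.

For (1), we work with linear maps $R\to K$ under convolution. For such maps $f_\alpha$, write $f_{\alpha_\bullet}=f_{\alpha_1}*\dots*f_{\alpha_k}$, so that $\mathrm{LJ}_{\alpha_\bullet}(\pi)=\pi_{\alpha_\bullet}$. Let $A$, respectively $A^-$, be the sum of the $\mathrm{LJ}_{\alpha_\bullet}$ over all sequences with strictly decreasing, respectively strictly increasing, slopes. These are ordered convolution products of the ring homomorphisms $\mathrm{LJ}_\mu$, so they are ring homomorphisms.

By Corollary 3.3.1, $\Psi\circ A$ and $A^-$ agree on each $\mathrm{St}_\Delta$, hence on $R$. Put $Y_\alpha=\Psi^{-1}\circ\mathrm{LJ}_\alpha$. By (2.1), this is the map we want to compute. The component of $A$ of rank and degree $\alpha$ now has two expansions:
$$A_\alpha=\sum_{\mu(\alpha_1)>\dots>\mu(\alpha_k)}\mathrm{LJ}_{\alpha_\bullet}=\sum_{\mu(\alpha_1)<\dots<\mu(\alpha_k)}Y_{\alpha_\bullet}.$$

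Consider
$$Z=\sum(-1)^{m-1}A_{\beta_1}*\dots*A_{\beta_m},$$
summed over sequences $\beta_\bullet$ with sum $\alpha$ and $S(\beta_\bullet)=\{1,\dots,m-1\}$. Both $\mathrm{LJ}_{\alpha_\bullet}$ and $Y_{\alpha_\bullet}$ take values on bundles $\ge\bigoplus\mathcal E_{\alpha_i}$, so all sums below are finite on each bundle.

Insert the first expansion. The coefficient of $\mathrm{LJ}_{\alpha_\bullet}$ in $Z$ is $\sum_C(-1)^{|C|}$, where $C$ runs over the sets of cut points with $N(\alpha_\bullet)\subset C\subset S(\alpha_\bullet)$. This equals $(-1)^{|S|}$ if $N=S$, and zero otherwise. So $Z(\pi)$ is the right side of (1).

Insert the second expansion. The coefficient of $Y_{\alpha_\bullet}$ is given by the same rule, with $N$ replaced by $N'=\{i:\mu(\alpha_i)\ge\mu(\alpha_{i+1})\}$. We claim that $N'\ne S$ when $k>1$. Put $h_i=\sum_{j\le i}(d_j-\mu(\alpha)n_j)$, so that $S=\{i:h_i<0\}$.

- If $S\ne\emptyset$, let $i$ be the last index at which $h_i$ is minimal. Then $\mu(\alpha_i)\le\mu(\alpha)<\mu(\alpha_{i+1})$, so $i\in S\smallsetminus N'$.
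- If $S=\emptyset$, then $\mu(\alpha_1)\ge\mu(\alpha)$. The slopes cannot strictly increase, so $N'\ne\emptyset$.

Hence $Z=Y_\alpha$, which proves (1). Part (3) follows by the same argument, exchanging $A$ with $A^-$ and $\Psi$ with $\Psi^{-1}$. ∎

## 4. Symplectic and odd orthogonal groups

Let $G_n$ be $\mathrm{Sp}_{2n}$ or split $\mathrm{SO}_{2n+1}$, and let $V_n$ be the standard representation of its dual group. In this section $T_w=T_{V_n,w}$ and $T=T_1$.

### 4.1. The last wall

Let $k=n(\Delta)$, and let $P$ be the standard parabolic with Levi $M=\mathrm{GL}_k\times G_{n-k}$. The nontrivial element of $N_{G_n}(M)/M$ conjugates $P$ to $P^-$. It acts on $\mathrm{Bun}_M$ by dualizing the rank $k$ bundle, and so exchanges $x_{\Delta,d}$ with $x_{\Delta^\vee,-d}$. Thus
$$e_{\Delta^\vee,-d}\text{ is the coefficient of }x_{\Delta,d}\text{ in }\mathrm{CT}_{P^-}.\tag{4.1}$$

Dualizing bundles also exchanges the degree-raising and degree-lowering Hecke operators for $\mathrm{GL}_k$. Since $V_n|_{\hat M}=\mathrm{std}\oplus\mathrm{std}^\vee\oplus V_{n-k}$, Propositions 2.2.1 and 3.2.1(1) give
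$$e_{\Delta,d}\,T_w-T_w\,e_{\Delta,d}=\varphi_\Delta(w)\,e_{\Delta,d-1}+\varphi_{\Delta^\vee}(w)\,e_{\Delta,d+1}.$$
Subtract the same identity for $(\Delta^\vee,-d)$ and apply $\mathrm{ell}$, using Corollary 2.3.3. We get
$$J_{\Delta,d}\,T_w-T_w\,J_{\Delta,d}=\varphi_\Delta(w)\,J_{\Delta,d-1}+\varphi_{\Delta^\vee}(w)\,J_{\Delta,d+1}.\tag{4.2}$$

**Lemma 4.1.1.** *The map $J_{\Delta,d}$ factors through $\mathrm{Ell}(G_n)$.*

*Proof.* By Theorem 2.1.1(2), $J_{\Delta,0}$ depends only on Jacquet modules of basic stalks. Suppose a basic stalk is induced from a representation $\sigma$ of a maximal Levi. By the geometric lemma, the elliptic part of its Jacquet module along $P$ vanishes unless this Levi is conjugate to $M$. In that case it is the sum of the two Weyl conjugates of $\mathrm{ell}(\sigma)$. Either way it is symmetric under $\Delta\leftrightarrow\Delta^\vee$. This proves the lemma for $d=0$.

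Suppose $\Delta\ne\Delta^\vee$. If $J_{\Delta,d}$ factors through $\mathrm{Ell}(G_n)$, then so does the left side of (4.2), by Corollary 2.3.3. By linear independence of $\varphi_\Delta$ and $\varphi_{\Delta^\vee}$, so do $J_{\Delta,d\pm1}$. This proves the lemma for such $\Delta$ and all $d$.

Suppose $\Delta=\Delta^\vee$. Then $J_{\Delta,-d}=-J_{\Delta,d}$, so we may assume $d>0$. Let $b'\in B(G_n)$ be the image of $(\mathcal E_{(k,d)},b_0)$, with $b_0\in B(G_{n-k})$ basic. By Theorem 2.1.1(3) and (4.1),
$$\mathrm{ell}\,(x-\Psi x)_{b'}=\sum_{n(\Gamma)=k}\mathrm{ell}(x_{\Gamma,d})\otimes J_{\Gamma,d}(x)_{b_0}.$$
Let $x=x_\chi$ run through a standard family. The terms with $\Gamma\ne\Gamma^\vee$ vanish by the previous paragraph. Only countably many irreducible representations can contribute to the remaining terms, since there are countably many self-dual segments and countably many elliptic representations of $(G_{n-k})_{b_0}(E)$. By Lemma 2.3.2, the sum vanishes for all $\chi$. The functions $\mathrm{ell}(x_{\Gamma,d})$ are linearly independent, so each term vanishes. ∎

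**Lemma 4.1.2.** *We have $J_{\Delta,d}=J_{\Delta,-d}$.*

*Proof.* Let $\iota$ be the identity of $\mathrm{SO}_{2n+1}$, or conjugation on $\mathrm{Sp}_{2n}$ by the similitude $\mathrm{diag}(1_n,-1_n)$. It preserves $P$ and acts on $M$ as $\mathrm{id}\times\iota$, so it commutes with $e_{\Delta,d}$. On each basic stratum, $\iota$ sends every irreducible representation to its contragredient [MVW, Chapter 4, II.1]. So does $\mathbb D$. Hence $\mathrm{ell}\circ\iota\mathbb D=\mathrm{ell}$, for both $G_n$ and $G_{n-k}$.

By Theorem 2.1.1(4), $\mathrm{ell}\,e_{\Delta,d}(\mathbb Dx)$ is the contragredient of the elliptic part of the coefficient of $x_{\Delta^\vee,d}$ in $\mathrm{CT}_{P^-}(x)$. By (4.1), that coefficient is $e_{\Delta,-d}(x)$. Therefore
$$\mathrm{ell}\circ e_{\Delta,d}\circ\iota\mathbb D=\mathrm{ell}\circ e_{\Delta,-d}.$$
Applying this to $\Delta$ and to $\Delta^\vee$ gives $J_{\Delta,d}\circ\iota\mathbb D=J_{\Delta,-d}$. By Lemma 4.1.1, the left side equals $J_{\Delta,d}$. ∎

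### 4.2. Proof of Theorem 1.2.3

If $\Delta=\Delta^\vee$, then $J_{\Delta,d}$ is both even and odd in $d$. So it vanishes, and the formula holds.

Suppose $\Delta\ne\Delta^\vee$. By Lemma 4.1.2, the left side of (4.2) is unchanged when $d$ is replaced by $-d$. Comparing the right sides gives
$$(\varphi_\Delta(w)-\varphi_{\Delta^\vee}(w))\,(J_{\Delta,d-1}-J_{\Delta,d+1})=0$$
for all $w$. So $J_{\Delta,d}$ depends only on the parity of $d$. Taking $d=0$ and $w=1$ in (4.2) gives the formula for odd $d$.

We now describe the recursion. For $s=((\Delta_1,d_1),\dots,(\Delta_m,d_m))$, with slopes $\mu_i=d_i/n(\Delta_i)$, put
$$f_s=\mathrm{ell}\circ e_{\Delta_m,d_m}\circ\dots\circ e_{\Delta_1,d_1}.$$
Transitivity of constant terms, Proposition 3.2.1(2) and Lemma 4.1.1 give two rules:
$$f_{\dots,(\Delta,d),(\Delta',d'),\dots}-f_{\dots,(\Delta',d'),(\Delta,d),\dots}=\epsilon(\Delta,\Delta')\,f_{\dots,(\Delta\cup\Delta',\,d+d'),\dots},$$
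$$f_{s,(\Delta,d)}-f_{s,(\Delta^\vee,-d)}=J_{\Delta,d}\circ f_s.$$
The moves on the left generate all signed permutations of the entries, and the sequences on the right are shorter. So finitely many applications express any $f_s$ in terms of the maps $J_{\Delta,d}$ computed above and of the $f_{s'}$ with $\mu'_1\ge\dots\ge\mu'_{m'}\ge0$. By Theorem 2.1.1(2) and (3), each such $f_{s'}(x)$ is read off from a Jacquet module of a stalk of $x$.

By the same theorem and (4.1), the $f_s(x)$ with $\mu_1\le\dots\le\mu_m\le0$ give the elliptic parts of all Jacquet modules of all costalks of $x$. Lemma 2.3.1 then reconstructs $\Psi x$. Finally, $[i_{b'}^*i_{b*}\tau]$ is the $b'$-component of $\Psi^{-1}(\tau)$. It is found by inverting a unitriangular matrix indexed by the finitely many points between $b$ and $b'$. ∎

## 5. Applications

We return to general linear groups.

### 5.1. Compact subgroups

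*Proof of Corollary 1.3.1.* Let $\bar K$ be the completed polynomial ring obtained from $K$ by identifying $x_{\Delta,d}$ with all of its unramified twists. Subsegments of $\Delta$ of equal length are unramified twists of each other. Reversing the sequence of lengths and degrees in a cut therefore shows that $a_{\Delta,d}$ and $a^-_{\Delta,d}$ have the same image in $\bar K$. By Corollary 3.3.1, so do $x$ and $\Psi x$, for every $x\in K$.

Unramified characters are trivial on compact subgroups. By Mackey's formula, the restriction of a monomial to a compact open subgroup thus depends only on its image in $\bar K$. ∎

### 5.2. Cleanness

*Proof of Corollary 1.3.2.* By (2.1), the condition is $\Psi(\tau)=\tau$. The representations in the statement are the irreducible ones which are monomials in the variables $x_{\{\rho\},d}$. These variables are fixed by $\Psi$, which proves one direction.

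Conversely, suppose $\Psi(\tau)=\tau$. Write $\tau$ as a polynomial in the variables of slope $\mu=\mu(\alpha)$. Let $x_{\Delta,d}$ be a variable occurring in it with $\Delta$ of maximal length, and suppose this length is at least two. Choose $\Delta=\Delta'|\Delta''$ and $d'+d''=d$ such that the two slopes are distinct.

View $\Psi(\tau)$ as a series in the variables of slope different from $\mu$, with coefficients in $R_\mu$. By Theorem 1.2.1(3), each monomial of $\Psi(x_{\Gamma,e})-x_{\Gamma,e}$ comes from a cut of $\Gamma$ and contains at least two such variables. It can contain $x_{\Delta',d'}x_{\Delta'',d''}$ only if $\Gamma\supset\Delta$. By maximality of $\Delta$, the coefficient of $x_{\Delta',d'}x_{\Delta'',d''}$ in $\Psi(\tau)$ is $\pm\,\partial\tau/\partial x_{\Delta,d}$. This is nonzero, a contradiction.

So $\tau$ is a polynomial in the $x_{\{\rho\},d}$. Since $\tau$ has a single cuspidal support, it is an integer multiple of a single monomial. Since it is irreducible, it equals that monomial. ∎

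### 5.3. Hecke operators between arbitrary strata

**Corollary 5.3.1.** *The degree-raising Hecke operator $T_w$ is the continuous derivation of $K$ with $T_w\,a_{\Delta,d}=\varphi_\Delta(w)\,a_{\Delta,d+1}$.*

*Proof.* Let $\partial$ be the continuous derivation with these values. It satisfies $e_{\Delta,d}\circ\partial=\varphi_\Delta(w)e_{\Delta,d-1}$. It is also a coderivation for $c$, as one checks on the generators $a_{\Delta,d}$ using $\varphi_{\Delta'|\Delta''}=\varphi_{\Delta'}+\varphi_{\Delta''}$. By (3.1) and Proposition 3.2.1(1), $T_w$ has both properties. So $e_s\circ T_w=e_s\circ\partial$ for all $s$, and Lemma 3.1.1(3) applies. ∎

The component from slope $-1/n$ to slope $0$ is the alternating sum of the cohomology of the Lubin–Tate tower, which was computed by Harris–Taylor [HT].
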